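\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\1}[1]{\mathbf{1}\{#1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
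\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\HM}{\textup{(M)}}
\newcommand{\HS}{\textup{(S$_\alpha$)}}
\newcommand{\HP}{\textup{(P)}}

\title{Two-speed diffusion-limited annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reaction $A+B\to\emptyset$ on $\Z^d$, in which two species of particles perform independent random walks, starting from Poisson fields of equal density, and unlike particles annihilate on contact. The species may have different jump rates and different jump laws. When both walks are centred with finite variance, we prove that the density at time $t$ has order $t^{-d/4}$ for $d\le4$ and order $t^{-1}$ for $d\ge4$. This extends a theorem of Bramson and Lebowitz, for simple random walks with equal rates, to the two-speed case. For $d\ge5$ we identify the leading constant. For $d\le3$, if the two covariance matrices are proportional, we show that the leading constant exists and that the rescaled system converges to the solution of a two-phase Stefan problem started from white noise. For heavy-tailed walks of index $\alpha<2$, the critical dimension is $2\alpha$ instead of $4$.
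\end{abstract}

\tableofcontents

\section{Introduction and main results}
\label{sec:intro}

\subsection{Diffusion-driven reactions}
\label{sec:background}

In diffusion-limited annihilation, particles of two types, $A$ and $B$, move as independent random walks, and a pair of unlike particles is destroyed whenever it shares a site. If the initial densities agree, the law of mass action predicts that the density $\rho_t$ of each type decays like $1/t$. Ovchinnikov \& Zeldovich~\cite{oz} and Toussaint \& Wilczek~\cite{tw} argued that this fails below dimension four, where the initial fluctuations create domains occupied by a single species, and that the correct order there is $t^{-d/4}$. The same exponents are predicted when the species diffuse at different speeds~\cite{lc}, and heavy-tailed jumps are predicted to lower the critical dimension~\cite{zks}.

Bramson \& Lebowitz~\cite{bl91} proved that $\rho_t$ has order $t^{-\min(d/4,1)}$ when both species perform simple random walk \emph{at the same rate}. In that setting they also described the spatial structure~\cite{bl91b}, and proved a Gaussian scaling limit for $d\le3$~\cite{bl01}. Equality of the rates is central to this work: it makes the difference between the numbers of $A$- and $B$-particles satisfy a linear stochastic heat equation.

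For unequal rates there is no closed linear equation, and much less is known. Cabezas, Rolla \& Sidoravicius~\cite{crs} proved a lower bound of order $1/t$. Johnson, Junge, Lyu \& Sivakoff~\cite{jjls} obtained, for $d\le3$, a lower bound of the predicted order up to a logarithmic factor. Both papers leave open the problem of finding the order of $\rho_t$, and for two mobile species with different rates we know of no earlier upper bound of the predicted order, in any dimension. The degenerate case in which one species is frozen is the \emph{parking process}: see~\cite{dgjls,jjls} and, for its critical scaling, the recent preprint of Bou-Rabee \& Panagiotis~\cite{bp}. Our hypotheses exclude that case.

In this paper we solve the problem for two mobile species. We find the order of $\rho_t$ in all dimensions (Theorem~\ref{thm:order}), and its exact asymptotics above the critical dimension (Theorem~\ref{thm:high}) and, for finite-variance walks with proportional covariances, below it (Theorem~\ref{thm:low}).

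One step of our proof resembles an argument that da~Costa, Thacker \& Wade~\cite[\S3.2]{ctw}, building on Lawler, Bramson \& Griffeath~\cite{lbg}, used for long-range internal diffusion-limited aggregation. That model is an annihilating system in which the vacant sites are frozen $B$-particles. The argument restarts the process at a convenient time, prolongs each walk beyond its absorption so that the walks become independent, and counts the prolonged walks that reach a target. A vacancy stops only one walker, so a large count forces the target to be filled. This \emph{over-filling} step is then repeated along a geometric sequence of scales, and it needs no moments beyond the second. We prove an analogue in which the vacancies move and the targets are meetings of unlike particles (Lemma~\ref{lem:overfill}). It gives both the upper bound on $\rho_t$ and the segregation of the species.

\subsection{Model and notation}
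\label{sec:model}

Fix $d\ge1$, a density $\mu>0$, and finite measures $\nu_A,\nu_B$ on $\Z^d\setminus\{0\}$, with total masses $|\nu_A|,|\nu_B|$. For $\bullet\in\{A,B\}$, let $X^\bullet$ be the continuous-time random walk from $0$ that jumps by $z$ at rate $\nu_\bullet(z)$. Write $p^\bullet_t(x):=\PP(X^\bullet_t=x)$, and
\[
L_\bullet f(x):=\sum_z\nu_\bullet(z)\bigl(f(x+z)-f(x)\bigr),\qquad
\psi_\bullet(\theta):=\sum_z\nu_\bullet(z)\bigl(1-\re^{i\theta\cdot z}\bigr).
\]
We use the following hypotheses, in which $\alpha\in(0,2]$.
\begin{description}
\item[\HM] For $\bullet\in\{A,B\}$, the support of $\nu_\bullet$ generates the group $\Z^d$, $\sum_z\nu_\bullet(z)|z|^2<\infty$, and $\sum_z\nu_\bullet(z)z=0$.
\item[\HS] There are $c_0,C_0\in(0,\infty)$ such that, for $\bullet\in\{A,B\}$ and all $\theta\in[-\pi,\pi]^d$,
\[ c_0|\theta|^\alpha\le\operatorname{Re}\psi_\bullet(\theta)\le|\psi_\bullet(\theta)|\le C_0|\theta|^\alpha. \]
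\end{description}

\begin{remark}
By Taylor expansion, \HM\ implies \HS\ with $\alpha=2$. For $\alpha<2$, hypothesis \HS\ holds if, for instance, each $\nu_\bullet$ is symmetric and comparable to $|z|^{-d-\alpha}$.
\end{remark}

Start with independent Poisson$(\mu)$ numbers of particles of each type at each site. Give particle $i$ an independent uniform mark in $[0,1]$, and an independent trajectory $(X_i(t))_{t\ge0}$, which is a copy of $X^A$ or $X^B$, according to type, translated to its starting site. The quadruples (type, starting site, trajectory, mark) form a Poisson process $\omega$. All particles are initially alive, and the following rule is applied at time $0$ and after every jump:
\begin{quote}
at a site with $m$ live $A$-particles and $n$ live $B$-particles, the $\min(m,n)$ highest-marked live particles of each type die.
\end{quote}
Let $A_t(x)$ and $B_t(x)$ be the numbers of live particles of each type at $x$ at time $t$, after the rule has been applied, and set $\xi_t:=A_t-B_t$. Trajectories continue after death; when we wish to stress this we call them \emph{extended}. Let $\cF_t$ be generated by the types, the marks, and the trajectories up to time $t$. The next result is proved in Appendix~\ref{sec:construction}.

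\begin{proposition}
\label{prop:exists}
The process is almost surely well defined, and its law is translation invariant. Moreover, $\rho_t:=\E A_t(0)=\E B_t(0)$ is strictly positive and non-increasing.
\end{proposition}

For independent $X^A$ and $X^B$, define the relative walk $R:=X^A-X^B$, and set
\begin{equation}
\label{eq:g-beta}
g_\tau:=\int_0^\tau\PP(R_u=0)\ud u,\quad\text{for }\tau\in[0,\infty],\qquad\text{and}\qquad\beta:=\min\Bigl(\frac{d}{2\alpha},1\Bigr).
\end{equation}
We write $\langle f,h\rangle:=\sum_xf(x)h(x)$, and $\|\cdot\|_q$ for the norm of $\ell^q(\Z^d)$. Constants $c,C\in(0,\infty)$ may change from line to line and, unless stated otherwise, depend only on $d,\mu,\nu_A,\nu_B$.

\subsection{Main results}
\label{sec:results}

Our first result says that the order of decay depends on the two walks only through~$\alpha$.

\begin{theorem}
\label{thm:order}
Suppose that \HS\ holds. Then
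\[ c\,t^{-\beta}\le\rho_t\le C\,t^{-\beta},\quad\text{for all }t\ge1. \]
In particular, under \HM, $\rho_t$ has order $t^{-d/4}$ if $d\le4$ and order $t^{-1}$ if $d\ge4$.
\end{theorem}

Above the critical dimension, the law of mass action is asymptotically exact.

\begin{theorem}
\label{thm:high}
Suppose that \HS\ holds and $d>2\alpha$. Then $\lim_{t\to\infty}t\rho_t=g_\infty\in(0,\infty)$.
\end{theorem}

\begin{remarks}
\label{rems:high}
\begin{enumerate}[label=(\roman*),wide,itemsep=1pt]
\item For simple random walks with jump rates $D_A,D_B>0$ and $d\ge5$, the limit is $1/(\gamma_d(D_A+D_B))$, where $\gamma_d$ is the escape probability of simple random walk.
\item The condition $d>2\alpha$ cannot be relaxed. When $d=2\alpha$, Lemma~\ref{lem:lower-fluct} gives $\liminf_{t\to\infty}t\rho_t\ge c\sqrt\mu$ with $c$ independent of $\mu$, and this exceeds $g_\infty$ for large $\mu$.
\item A lower bound of order $1/t$ for unequal rates is due to~\cite{crs}. We give a different proof, which also yields the sharp constant.
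\end{enumerate}
\end{remarks}

Below the critical dimension the asymptotics are governed by a nonlinear equation. Here we suppose \HM, together with the following condition.
\begin{description}
\item[\HP] There are $D_A,D_B>0$ and a positive-definite matrix $Q$ such that $\sum_z\nu_\bullet(z)zz^{\top}=D_\bullet Q$ for $\bullet\in\{A,B\}$.
\end{description}
Under \HM, this is automatic if $d=1$, or if the species use one step distribution at two different rates. Set $\cL:=\frac12\sum_{k,l}Q_{kl}\partial_k\partial_l$ and $\varphi(v):=D_Av^+-D_Bv^-$, where $v^\pm:=\max(\pm v,0)$. The two-phase Stefan problem without latent heat, started from a distribution $W$ on $\R^d$, is
\begin{equation}
\label{eq:stefan}
\partial_tu=\cL\varphi(u),\qquad u(0,\cdot)=W.
\end{equation}
By a \emph{solution} of~\eqref{eq:stefan} we mean a measurable function $u$ on $(0,\infty)\times\R^d$ such that
\begin{equation}
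\label{eq:growth}
\operatorname*{ess\,sup}_{0<t<T,\;x\in\R^d}\frac{t^{7/8}|u(t,x)|}{1+|x|}<\infty,\quad\text{for every }T<\infty,
\end{equation}
and, for every $h\in C_c^\infty([0,\infty)\times\R^d)$,
\begin{equation}
\label{eq:weak}
W(h(0,\cdot))+\iint\bigl(u\,\partial_th+\varphi(u)\,\cL h\bigr)\ud x\ud t=0.
\end{equation}
For real $N\ge1$, define random measures on $[0,\infty)\times\R^d$ and on $\R^d$, respectively, by
\[
\fa_N(h):=N^{-d/2}\int_0^\infty\sum_yA_{N^2t}(y)\,h(t,y/N)\ud t,\qquad
W_N:=N^{-d/2}\sum_y\xi_0(y)\,\delta_{y/N},
\]
and define $\fb_N$ in the same way as $\fa_N$, with $B$ in place of $A$. We use the vague topology for $\fa_N,\fb_N$, and that of $H^{-2}_{\mathrm{loc}}(\R^d)$ for $W_N$.

\begin{theorem}
\label{thm:low}
Suppose that \HM\ and \HP\ hold and $d\le3$. Let $W$ be Gaussian white noise on $\R^d$ with $\Var W(f)=2\mu\int f^2$. Then \eqref{eq:stefan} almost surely has a unique solution $u$, and
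\[ (\fa_N,\fb_N,W_N)\longrightarrow(u^+\ud t\ud x,\;u^-\ud t\ud x,\;W)\quad\text{in distribution, as }N\to\infty. \]
Moreover,
\begin{equation}
\label{eq:constant}
\lim_{t\to\infty}t^{d/4}\rho_t=\Bigl(1-\frac d4\Bigr)\,\E\int_0^1\!\!\int_{[0,1]^d}u^+(t,x)\ud x\ud t\in(0,\infty).
\end{equation}
\end{theorem}

\begin{remarks}
\begin{enumerate}[label=(\roman*),wide,itemsep=1pt]
\item The limiting densities $u^+$ and $u^-$ have product zero, so the species segregate.
\item If $D_A=D_B=D$, then \eqref{eq:stefan} is the heat equation, and the limit in~\eqref{eq:constant} equals $(\mu/\pi)^{1/2}(4\pi D)^{-d/4}(\det Q)^{-1/4}$. For simple random walk this is the case treated in~\cite{bl01}.
\item Stefan problems are known to arise from two-species lattice gases with macroscopic initial profiles~\cite{funaki,dfpv}. In Theorem~\ref{thm:low} the initial profile is flat, the density tends to zero, and the limit is driven by the initial fluctuations.
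\end{enumerate}
\end{remarks}

\subsection{Overview and discussion}
\label{sec:discussion}

Two mechanisms compete. A region of diameter $t^{1/\alpha}$ initially holds an excess of one species of order $t^{d/(2\alpha)}$. The reaction conserves this excess, and the walks need a time of order $t$ to disperse it, so a density of order $t^{-d/(2\alpha)}$ survives. On the other hand, well-mixed species should obey $\rho_t'\approx-\rho_t^2/g_\infty$, which gives $\rho_t\approx g_\infty/t$. The slower decay prevails.

To make this rigorous one must show that the dynamics cannot amplify the local imbalance between the species. For equal rates this comes from linearity. We use instead the fact that one extra initial particle changes the configuration at any later time by exactly one particle, a \emph{tracer} of the kind used in~\cite{crs,jjls}. However the tracer moves, the Poincar\'e inequality then bounds the fluctuations at time $t$ by those of the initial Poisson field (Lemma~\ref{lem:variance}). A variance estimate plays a similar part in the work of van den Berg \& Kesten~\cite{bk} on coalescing walks, which is the model for our proof of Theorem~\ref{thm:high}. The alternative `either the species are locally unbalanced or many particles die' goes back to~\cite{bl91}.

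Section~\ref{sec:ingredients} collects estimates for random walks and for functionals of $\omega$. Section~\ref{sec:bounds} proves the over-filling lemma and Theorems~\ref{thm:order} and~\ref{thm:high}. Section~\ref{sec:limit} proves Theorem~\ref{thm:low}. The construction of the process and of the tracer is in Appendix~\ref{sec:construction}, and uniqueness for~\eqref{eq:stefan} is in Appendix~\ref{sec:uniqueness}.

We end the introduction with three questions that our arguments do not answer.

\begin{problem}
Suppose that \HM\ holds and $d=4$. Does $t\rho_t$ converge?
\end{problem}

\begin{problem}
Find the scaling limit for $d\le3$ without \HP, and for $d<2\alpha$ when the walks are attracted to stable laws with $\alpha<2$.
\end{problem}

Our only use of \HP\ that is more than notational is in Appendix~\ref{sec:uniqueness}.

\begin{problem}
For unequal initial densities and unequal rates, find the decay of the minority species. For equal rates this is done in~\cite{bl91}.
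\end{problem}

\section{Ingredients from random walks and Poisson processes}
\label{sec:ingredients}

\subsection{Random walk estimates}

Set $J:=|\nu_A|+|\nu_B|$, which is the jump rate of $R$, and define
\[ H_\tau(z):=\PP(R_u=z\text{ for some }u\le\tau),\qquad r_\tau:=\sum_zH_\tau(z). \]
Thus $H_\tau(y-x)$ is the probability that an $A$-walk from $x$ meets a $B$-walk from $y$ by time $\tau$, and $r_\tau\le1+J\tau$ is the expected range of $R$.

\begin{lemma}
\label{lem:walk}
Suppose that \HS\ holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|p^\bullet_t\|_2\le C(1+t)^{-d/(2\alpha)}$ for all $t\ge0$.
\item $g_\tau/\tau\le C\tau^{-\beta}$ for all $\tau\ge1$. If $d<2\alpha$, then $g_\tau/\tau=o(\tau^{-\beta})$ as $\tau\to\infty$.
\item If $d>\alpha$, then $g_\infty<\infty$ and $r_\tau/\tau\to1/g_\infty$ as $\tau\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parseval's identity gives $\|p_t^\bullet\|_2^2=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\re^{-2t\operatorname{Re}\psi_\bullet}\ud\theta$, and (i) follows. Hence $\PP(R_u=0)=\langle p^A_u,p^B_u\rangle\le C(1+u)^{-d/\alpha}$, which gives (ii) and the first claim in (iii). Let $\gamma$ be the escape probability of the jump chain of $R$. Then $g_\infty=1/(J\gamma)$, while the expected range of that chain after $n$ steps is $(\gamma+o(1))n$~\cite[\S4]{spitzer}. So $r_\tau/\tau\to J\gamma$.
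\end{proof}

Under \HM, Fourier inversion gives the local central limit theorem for $p^\bullet_t$, and by Scheff\'e's lemma it holds in $\ell^1$. Consequently, for each $\kappa>0$,
\begin{equation}
\label{eq:llt}
\lim_{\delta\to0}\limsup_{N\to\infty}\;\sup\bigl\|p^\bullet_u(y-\cdot)-p^\bullet_{u'}(y'-\cdot)\bigr\|_1=0,
\end{equation}
where the supremum is over $u,u'\in[\kappa N^2/2,\kappa N^2]$ with $|u-u'|\le\delta N^2$, and over $y,y'\in\Z^d$ with $|y-y'|_\infty\le\delta N$.

\subsection{Tracers and Poisson inequalities}
\label{sec:poisson}

Add to $\omega$ one particle, of a given type and started at $x$, with an independent trajectory and mark. Denote by $A'_t,B'_t$ the resulting counts. The following lemma is proved in Appendix~\ref{sec:construction}.

\begin{lemma}
\label{lem:tracer}
There is an adapted process $(Y^x_t,\sigma^x_t)\in\Z^d\times\{A,B\}$, with $Y_0^x=x$, such that almost surely, for all $t\ge0$,
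\[ A'_t-A_t=\pm\1{\sigma^x_t=A}\,\delta_{Y^x_t},\qquad B'_t-B_t=\mp\1{\sigma^x_t=B}\,\delta_{Y^x_t}. \]
The upper signs apply if the new particle has type $A$, and the lower signs otherwise. The process $Y^x$ jumps by $z$ at rate $\nu_{\sigma^x_{t-}}(z)$, and the law of $Y^x-x$ does not depend on $x$.
\end{lemma}

The last statement implies that the kernel $\PP(Y_t^x=y)$ is doubly stochastic:
\begin{equation}
\label{eq:doubly}
\sum_x\PP(Y^x_t=y)=1,\quad\text{for all }y\in\Z^d.
\end{equation}

We quote four facts about a Poisson process $\omega$ with $\sigma$-finite intensity $\Lambda$. Let $F,G$ be square-integrable functionals, and write $\nabla_\zeta F:=F(\omega+\delta_\zeta)-F(\omega)$. Conditions on $\nabla_\zeta F$ and $\nabla_\zeta G$ are required almost surely, for $\Lambda$-almost every $\zeta$.
\begin{itemize}
\item \emph{Poincar\'e inequality}~\cite[Theorem~18.7]{lp}: $\Var F\le\int\E(\nabla_\zeta F)^2\,\Lambda(\mathrm{d}\zeta)$.
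\item \emph{Harris inequality}~\cite[Theorem~20.4 and its proof]{lp}: if $\nabla_\zeta F\ge0\ge\nabla_\zeta G$ for $\zeta$ in some fixed set, and $\nabla_\zeta F\le0\le\nabla_\zeta G$ on its complement, then $\Cov(F,G)\le0$.
\item \emph{Mecke formula}~\cite[Theorem~4.1]{lp}, in the form: if $\phi\in L^1(\Lambda)\cap L^2(\Lambda)$, then $\Cov(F,\sum_{\zeta\in\omega}\phi(\zeta))=\int\phi(\zeta)\,\E\nabla_\zeta F\,\Lambda(\mathrm{d}\zeta)$.
\item \emph{Wu's inequality}~\cite[Proposition~3.1]{wu}: if $|\nabla_\zeta F|\le\eta$ and $\int(\nabla_\zeta F)^2\Lambda(\mathrm{d}\zeta)\le v$, then $\PP(F-\E F>\lambda)\le\exp\{-\frac{\lambda}{2\eta}\log(1+\eta\lambda/v)\}$ for $\lambda>0$.
\end{itemize}

\begin{lemma}
\label{lem:variance}
Let $t\ge0$ and $f,h\in\ell^1(\Z^d)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each of $\langle f,A_t\rangle$, $\langle f,B_t\rangle$, $\langle f,\xi_t\rangle$ has variance at most $2\mu\|f\|_2^2$.
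\item If $f,h\ge0$, then
\[ \E[A_t(0)\langle f,B_t\rangle]\le\rho_t^2\|f\|_1,\qquad
\E[A_t(0)\langle f,B_t\rangle\langle h,B_t\rangle]\le\rho_t^3\|f\|_1\|h\|_1+2\mu\rho_t\|f\|_2\|h\|_2, \]
and the same bounds hold with $A$ and $B$ exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
The counts are dominated by those of the extended trajectories, which are Poisson, so all these variables have finite moments. By Lemma~\ref{lem:tracer}, adding a particle at $x$ changes each variable in (i) by at most $|f(Y_t^x)|$. By~\eqref{eq:doubly}, $\sum_x\E f(Y^x_t)^2=\|f\|_2^2$. Summing over the two types in the Poincar\'e inequality gives (i).

By Lemma~\ref{lem:tracer} again, adding an $A$-particle cannot decrease $A_t$ or increase $B_t$, and the reverse is true for a $B$-particle. So the Harris inequality applies to $F=A_t(0)$, with $G=\langle f,B_t\rangle$ or $G=\langle f,B_t\rangle\langle h,B_t\rangle$. In the second case we bound $\E G$ using (i) and the Cauchy--Schwarz inequality.
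\end{proof}

\section{Proofs of the bounds on the density}
\label{sec:bounds}

\subsection{Upper bounds: overview and heuristics}

The upper bound in Theorem~\ref{thm:order} is obtained in four steps.
\begin{enumerate}
\item Restart at time $s$, and follow the extended trajectories of the live particles for a time $\tau$. Given $\cF_s$, they are independent random walks.
\item If $\rho_s$ is a large multiple of $\tau^{-\beta}$, Lemma~\ref{lem:variance} shows that the smoothed densities of both species are close to $\rho_s$ at most sites. The extended trajectories therefore meet often.
\item Every meeting involves a dead particle, and a single particle can account for only a limited share of the meetings. Hence a fixed fraction of the particles must die.
\item Repeat along a geometric sequence of times.
\end{enumerate}
Step~3 is the over-filling step. Although the two walks in a meeting may belong to particles that died long before, the step uses no information about who killed whom.

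\subsection{Preliminaries}
\label{sec:prelim}

Fix $s\ge0$ and $\tau>0$, and write $\rho:=\rho_s$ and $\Delta:=\rho_s-\rho_{s+\tau}$. Let $\cA$ and $\cB$ be the sets of $A$- and $B$-particles alive at time $s$. Given $\cF_s$, the expected numbers of their extended trajectories at $x$ at time $s+u$ are
\[ a_u(x):=\sum_yA_s(y)\,p^A_u(x-y),\qquad b_u(x):=\sum_yB_s(y)\,p^B_u(x-y). \]
Both have mean $\rho$. Under \HS, Lemmas~\ref{lem:walk}(i) and~\ref{lem:variance}(i) give
\begin{equation}
\label{eq:var-ab}
\Var a_u(x)+\Var b_u(x)\le C(1+u)^{-d/\alpha}.
\end{equation}

We use $\Eb$ for expectations per site. For non-negative variables $Z_i$ that are attached to the particles in a translation-covariant way, we set
\[ \Eb\sum_iZ_i:=\E\sum_iZ_i\,\1{X_i(s)=0}. \]
The \emph{mass transport principle} states that $\E\sum_ym(0,y)=\E\sum_ym(y,0)$ whenever $m\ge0$ and $\E m(x,y)$ depends only on $y-x$. It allows us to anchor a term at the position of any particle that it involves, at any time. For example,
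\begin{equation}
\label{eq:dead}
\Eb\sum_{i\in\cA}\1{i\text{ is dead at time }s+\tau}=\Delta,
\end{equation}
and likewise for $\cB$.

The extent to which the species coexist is measured by
\[ M(s,\tau):=\frac2\tau\int_{\tau/2}^\tau\E\min\bigl(a_u(0),b_u(0)\bigr)\ud u. \]

\begin{lemma}[Over-filling]
\label{lem:overfill}
For all $s\ge0$ and $\tau>0$,
\[ M(s,\tau)^4\le36\,\rho^2\Bigl(\rho+\frac{4g_\tau}{\tau}\Bigr)\Delta. \]
\end{lemma}
\begin{proof}
Define the $\cF_s$-measurable weights $\chi_u(x):=1/\max(a_u(x),b_u(x),\rho)$. For $i\in\cA$ and $k\in\cB$, set
\[ T_{ik}:=\int_{\tau/2}^\tau\chi_u(X_i(s+u))\,\1{X_i(s+u)=X_k(s+u)}\ud u, \]
and let $T_i:=\sum_{k\in\cB}T_{ik}$ and $T_k:=\sum_{i\in\cA}T_{ik}$. Anchoring each meeting at the site where it occurs, we get
\begin{equation}
\label{eq:first-moment}
\Eb\sum_{i,k}T_{ik}=\frac\tau2\,\bar m,\quad\text{where }\bar m:=\frac2\tau\int_{\tau/2}^\tau\E\bigl[\chi_u(0)a_u(0)b_u(0)\bigr]\ud u.
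\end{equation}
Live particles of opposite types never share a site. So if $T_{ik}>0$, then at least one of $i,k$ is dead at time $s+\tau$, and therefore
\begin{equation}
\label{eq:cover}
\Eb\sum_{i,k}T_{ik}\le\Eb\sum_{i\in\cA}T_i\,\1{i\text{ is dead at }s+\tau}+\Eb\sum_{k\in\cB}T_k\,\1{k\text{ is dead at }s+\tau}.
\end{equation}

We next bound the second moment of $T_i$. Given $\cF_s$ and $X_i$, the variables $T_{ik}$, $k\in\cB$, are independent, and
\[ \sum_k\E[T_{ik}\mid\cF_s,X_i]=\int_{\tau/2}^\tau(\chi_ub_u)(X_i(s+u))\ud u\le\frac\tau2. \]
Two trajectories that are together at some time spend an expected time at most $g_\tau$ together during the next $\tau$ units of time. Since $\chi\le1/\rho$, the Markov property gives $\E[T_{ik}^2\mid\cF_s]\le(2g_\tau/\rho)\,\E[T_{ik}\mid\cF_s]$. Hence
\[ \E[T_i^2\mid\cF_s]\le\frac{\tau^2}4+\frac{\tau g_\tau}\rho,\quad\text{and so}\quad\Eb\sum_{i\in\cA}T_i^2\le\frac{\tau^2}4\Bigl(\rho+\frac{4g_\tau}\tau\Bigr). \]
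The same bound holds for $\cB$. Apply the Cauchy--Schwarz inequality to each term on the right of~\eqref{eq:cover}, and use~\eqref{eq:dead} and~\eqref{eq:first-moment}. This gives $\bar m^2\le4(\rho+4g_\tau/\tau)\Delta$.

Finally, $\min(a_u,b_u)\le(\chi_ua_ub_u)^{1/2}\chi_u^{-1/2}$ and $\E[1/\chi_u(0)]\le3\rho$. A further application of the Cauchy--Schwarz inequality gives $M(s,\tau)^2\le3\rho\bar m$, and the lemma follows.
\end{proof}

\subsection{The upper bound}

\begin{proposition}
\label{prop:upper}
Suppose that \HS\ holds. Then $\rho_t\le Ct^{-\beta}$ for all $t>0$.
\end{proposition}
\begin{proof}
Let $\tau\ge1$. We have $\min(a_u,b_u)\ge\rho-|a_u-\rho|-|b_u-\rho|$, so $M(s,\tau)\ge\rho-C\tau^{-\beta}$ by~\eqref{eq:var-ab}. Using also Lemma~\ref{lem:walk}(ii), choose $K\ge\mu$ so large that $\rho\ge K\tau^{-\beta}$ implies both $M(s,\tau)\ge\rho/2$ and $4g_\tau/\tau\le\rho$. In that case Lemma~\ref{lem:overfill} gives $\Delta\ge\rho/1152$. Thus, with $q:=1-1/1152$,
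\begin{equation}
\label{eq:step}
\rho_{s+\tau}\le q\rho_s\quad\text{whenever }\tau\ge1\text{ and }\rho_s\ge K\tau^{-\beta}.
\end{equation}
Define $\tau_n\ge1$ by $K\tau_n^{-\beta}=\mu q^{n+1}$, and set $s_0:=0$ and $s_{n+1}:=s_n+\tau_n$. We claim that $\rho_{s_n}\le\mu q^n$ for all $n$. This is clear for $n=0$. The inductive step follows from monotonicity if $\rho_{s_n}\le\mu q^{n+1}$, and from~\eqref{eq:step} otherwise. Since $s_{n+1}\le Cq^{-n/\beta}$, we obtain $\rho_t\le\mu q^n\le Ct^{-\beta}$ for $t\in[s_n,s_{n+1}]$.
\end{proof}

\subsection{Lower bounds}

We prove one lower bound for each of the mechanisms described in \S\ref{sec:discussion}.

\begin{lemma}
\label{lem:lower-mass}
For all $t\ge0$, $1/\rho_t\le1/\rho_0+Jt$. If \HS\ holds and $d>\alpha$, then also $\liminf_{t\to\infty}t\rho_t\ge g_\infty$.
\end{lemma}
\begin{proof}
A particle of $\cA$ that dies by time $s+\tau$ must meet the trajectory of a particle of $\cB$. Since $A_s(0)B_s(0)=0$, it follows from~\eqref{eq:dead} and Lemma~\ref{lem:variance}(ii) that
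\begin{equation}
\label{eq:few-deaths}
\rho_s-\rho_{s+\tau}\le\sum_{z\ne0}H_\tau(z)\,\E[A_s(0)B_s(z)]\le(r_\tau-1)\rho_s^2\le J\tau\rho_s^2.
\end{equation}
So $t\mapsto\rho_t$ is Lipschitz and $(1/\rho_t)'\le J$ almost everywhere, which proves the first claim. For the second, fix $\tau$. As $\rho_s\to0$ by Proposition~\ref{prop:upper}, \eqref{eq:few-deaths} gives, for large $s$,
\[ \frac1{\rho_{s+\tau}}-\frac1{\rho_s}\le\frac{r_\tau}{1-r_\tau\rho_s}=r_\tau+o(1). \]
Hence $\limsup_{t\to\infty}1/(t\rho_t)\le r_\tau/\tau$. Let $\tau\to\infty$ and use Lemma~\ref{lem:walk}(iii).
\end{proof}

\begin{lemma}
\label{lem:lower-fluct}
Suppose that \HS\ holds. Then $\liminf_{t\to\infty}t^{d/(2\alpha)}\rho_t\ge c\sqrt\mu$, where $c>0$ depends only on $d$, $\alpha$ and $C_0$.
\end{lemma}
\begin{proof}
Fix a non-zero real Schwartz function $\phi$ on $\R^d$ whose Fourier transform is supported in the unit ball. Set $N:=(32C_0t)^{1/\alpha}$, take $t$ so large that $N\ge1$, and let $f(x):=\phi(x/N)$. The Fourier transform of $f$ on $[-\pi,\pi]^d$ vanishes for $|\theta|>1/N$, so $\|L_\bullet f\|_2\le C_0N^{-\alpha}\|f\|_2$.

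Let $F_t:=\langle f,\xi_t\rangle$, which has mean $0$. The variable $F_0$ is the sum over all particles of $f$ at the starting site, with sign $+$ for type $A$ and $-$ for type $B$. By the Mecke formula and Lemma~\ref{lem:tracer},
\[ \Cov(F_t,F_0)=\mu\sum_{\text{types}}\;\sum_xf(x)\,\E f(Y^x_t), \]
where the outer sum is over the type of the added particle. The jump rates of the tracer give
\[ |\E f(Y_t^x)-f(x)|\le\int_0^t\E\bigl[(|L_Af|+|L_Bf|)(Y^x_u)\bigr]\ud u. \]
A doubly stochastic kernel is a contraction on $\ell^2$. So, as a function of $x$, the right-hand side has $\ell^2$ norm at most $2C_0tN^{-\alpha}\|f\|_2=\|f\|_2/16$. Hence $\Cov(F_t,F_0)\ge\frac{15}8\mu\|f\|_2^2$, and Lemma~\ref{lem:variance}(i) yields
\[ \E(F_t-F_0)^2\le\Bigl(4-\frac{15}4\Bigr)\mu\|f\|_2^2=\frac\mu4\|f\|_2^2. \]
The $\xi_0(x)$ are i.i.d.\ with variance $2\mu$, so the central limit theorem gives $\E|F_0|/\|f\|_2\to2\sqrt{\mu/\pi}>\sqrt\mu$ as $t\to\infty$. Thus, for all large $t$,
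\[ 2\rho_t\|f\|_1\ge\E|F_t|\ge\tfrac12\sqrt\mu\,\|f\|_2. \]
Since $\|f\|_2/\|f\|_1$ is asymptotic to a constant multiple of $N^{-d/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The upper bound is Proposition~\ref{prop:upper}. The lower bound follows from Lemma~\ref{lem:lower-mass} if $d\ge2\alpha$. If $d<2\alpha$, it follows from Lemma~\ref{lem:lower-fluct}, together with the positivity and monotonicity of $\rho_t$.
\end{proof}

\subsection{Above the critical dimension}

To obtain the sharp constant we use a window so short that most meetings are isolated. Each isolated meeting causes exactly one annihilation.

\begin{proposition}
\label{prop:sharp}
Suppose that \HS\ holds and $d>2\alpha$. There is $C_1<\infty$ such that, for every $\eps\in(0,1/2)$ and all $s\ge s(\eps)$, with $\tau:=\eps/\rho_s$,
\[ \rho_s-\rho_{s+\tau}\ge\Bigl(\frac1{g_\infty}-C_1\eps\Bigr)\tau\rho_s^2. \]
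\end{proposition}
\begin{proof}
In this proof, constants do not depend on $\eps$, and $o(\cdot)$ refers to $s\to\infty$ with $\eps$ fixed. Note that $\rho\to0$ and $\tau\to\infty$. For $i\in\cA$ and $k\in\cB$, let $I_{ik}$ be the indicator that their extended trajectories meet during $[s,s+\tau]$, and let $I'_{ik}$ be the indicator that they meet during $[s+\eps\tau,s+\tau]$. If $I'_{ik}=1$, while $I_{il}=0$ for all $l\in\cB\setminus\{k\}$ and $I_{jk}=0$ for all $j\in\cA\setminus\{i\}$, then $i$ and $k$ annihilate each other. Distinct pairs of this kind involve distinct particles. Hence
\begin{equation}
\label{eq:isolated}
\Delta\ge\Eb\sum_{i,k}I'_{ik}-\Eb\sum_{i,\,k\ne l}I'_{ik}I_{il}-\Eb\sum_{i\ne j,\,k}I'_{ik}I_{jk}.
\end{equation}

For the first term, anchor each pair at $X_i(s+\eps\tau)$. The Markov property and~\eqref{eq:var-ab} give
\[ \Eb\sum_{i,k}I'_{ik}=\sum_zH_{(1-\eps)\tau}(z)\,\E[a_{\eps\tau}(0)b_{\eps\tau}(z)]\ge r_{(1-\eps)\tau}\bigl(\rho^2-C(\eps\tau)^{-d/\alpha}\bigr). \]
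Since $\eps\tau=\eps^2/\rho$ and $d>2\alpha$, we have $(\eps\tau)^{-d/\alpha}=o(\rho^2)$. So, by Lemma~\ref{lem:walk}(iii),
\begin{equation}
\label{eq:edges}
\Eb\sum_{i,k}I'_{ik}\ge\Bigl(\frac{1-\eps}{g_\infty}-o(1)\Bigr)\tau\rho^2.
\end{equation}

For the second term, let $\Gamma$ be an independent copy of $X^A$. For $v\in\{0,\eps\tau\}$, let $h_v(y)$ be the conditional probability, given $\Gamma$, that a $B$-walk started from $y$ meets $\Gamma$ during $[v,\tau]$. Given $\cF_s$ and $X_i$, the trajectories of distinct $B$-particles are independent. Applying Lemma~\ref{lem:variance}(ii) conditionally on $\Gamma$, we get
\begin{align}
\Eb\sum_{i,\,k\ne l}I'_{ik}I_{il}&\le\E\bigl[A_s(0)\langle h_{\eps\tau},B_s\rangle\langle h_0,B_s\rangle\bigr]\nonumber\\
&\le\rho^3\,\E\|h_0\|_1^2+2\mu\rho\,\E\bigl[\|h_{\eps\tau}\|_2\|h_0\|_2\bigr].\label{eq:triples}
\end{align}
The first meeting in $[v,\tau]$ occurs at time $v$, or at a jump of $\Gamma$, or at a jump of the $B$-walk. Writing $\mathcal J$ for the set of jump times of $\Gamma$, we therefore have
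\[ h_v(y)\le p^B_v(\Gamma_v-y)+\sum_{u\in\mathcal J\cap(v,\tau]}p^B_u(\Gamma_u-y)+\int_v^\tau\sum_z\nu_B(z)\,p^B_u(\Gamma_u-z-y)\ud u, \]
and so, for $q\in\{1,2\}$,
\[ \|h_v\|_q\le\|p^B_v\|_q+\sum_{u\in\mathcal J\cap(v,\tau]}\|p^B_u\|_q+|\nu_B|\int_v^\tau\|p^B_u\|_q\ud u. \]
Here $\mathcal J$ is a Poisson process of rate $|\nu_A|$. Taking $q=1$ gives $\E\|h_0\|_1^2\le C\tau^2$ for $\tau\ge1$. Since $d>2\alpha$, Lemma~\ref{lem:walk}(i) shows that $u\mapsto\|p^B_u\|_2$ is bounded and integrable, and tends to~$0$. So taking $q=2$ gives $\E\|h_0\|_2^2\le C$ and $\E\|h_{\eps\tau}\|_2^2=o(1)$. As $\tau\rho=\eps$, the right-hand side of~\eqref{eq:triples} is at most $(C\eps+o(1))\tau\rho^2$.

The third term in~\eqref{eq:isolated} is bounded in the same way, with the types exchanged. Together with~\eqref{eq:edges}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
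By Lemma~\ref{lem:lower-mass}, it remains to bound $\limsup_{t\to\infty}t\rho_t$. Fix $\eps$ so small that $\kappa:=1/g_\infty-C_1\eps>0$. Take $s_0\ge\max(1,s(\eps))$, and set $s_{n+1}:=s_n+\eps/\rho_{s_n}$, so that $s_n\to\infty$. By Proposition~\ref{prop:sharp},
\[ \frac1{\rho_{s_{n+1}}}-\frac1{\rho_{s_n}}\ge\frac{\rho_{s_n}-\rho_{s_{n+1}}}{\rho_{s_n}^2}\ge\kappa(s_{n+1}-s_n), \]
whence $1/\rho_{s_n}\ge\kappa(s_n-s_0)$. Lemma~\ref{lem:lower-mass} gives $s_{n+1}\le(1+C\eps)s_n$. For $t\in[s_n,s_{n+1}]$ we have $t\rho_t\le s_{n+1}\rho_{s_n}$, so $\limsup_{t\to\infty}t\rho_t\le(1+C\eps)/\kappa$. Now let $\eps\to0$.
\end{proof}

\section{Proof of the scaling limit}
\label{sec:limit}

\subsection{Overview and limit points}

Throughout this section, \HM\ and \HP\ hold and $d\le3$. We show that every limit point of $(\fa_N,\fb_N,W_N)$ satisfies a linear identity (Lemma~\ref{lem:limit}), has densities that obey~\eqref{eq:growth} (Lemma~\ref{lem:growth}), and is segregated (Lemma~\ref{lem:segregation}). Segregation turns the linear identity into~\eqref{eq:weak}. The proof is completed by the following deterministic result, proved in Appendix~\ref{sec:uniqueness}.

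\begin{lemma}
\label{lem:unique}
For each distribution $W$, any two solutions of~\eqref{eq:stefan} agree almost everywhere.
\end{lemma}

By Proposition~\ref{prop:upper},
\begin{equation}
\label{eq:scaled-density}
N^{d/2}\rho_{N^2t}\le Ct^{-d/4},\quad\text{for all }N\ge1\text{ and }t>0,
\end{equation}
and the right-hand side is integrable at $t=0$. So $\fa_N$ and $\fb_N$ are tight. The intensity of any limit is at most $Ct^{-d/4}\ud t\ud x$; in particular, it almost surely gives no mass to $\{t=0\}$, or to the boundary of a given box. The family $W_N$ is bounded in mean square in $H^{-7/4}_{\mathrm{loc}}$, so it is tight in $H^{-2}_{\mathrm{loc}}$. By the central limit theorem, it converges to the white noise in Theorem~\ref{thm:low}.

Let $(\fa,\fb,W)$ be the limit in distribution of $(\fa_N,\fb_N,W_N)$ along some sequence $N\to\infty$.

\begin{lemma}
\label{lem:limit}
Almost surely, for all $h\in C_c^\infty([0,\infty)\times\R^d)$,
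\begin{equation}
\label{eq:linear}
W(h(0,\cdot))+\fa(\partial_th+D_A\cL h)-\fb(\partial_th+D_B\cL h)=0.
\end{equation}
Moreover, $(\partial_t-D_A\cL)\fa\le0$ and $(\partial_t-D_B\cL)\fb\le0$ as distributions on $(0,\infty)\times\R^d$.
\end{lemma}
\begin{proof}
Fix $h$, vanishing for $t\ge T$, and set $h_N(s,y):=h(s/N^2,y/N)$. In this proof constants may depend on $h$. Apply Dynkin's formula to each trajectory up to the death of its particle, and sum over the $A$-particles. This gives
\begin{equation}
\label{eq:dynkin}
0=\langle h_N(0,\cdot),A_0\rangle+\int_0^\infty\bigl\langle(\partial_s+L_A)h_N,A_s\bigr\rangle\ud s+\mathcal M_A-\mathcal K,
\end{equation}
where $\mathcal M_A$ is the terminal value of a martingale, and $\mathcal K$ is the sum of $h_N$ over the times and places of all annihilations after time $0$. The same identity holds for $B$, with the same $\mathcal K$. By finite variance and~\eqref{eq:scaled-density},
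\[ \E\mathcal M_A^2=\int_0^{N^2T}\rho_s\sum_{y,z}\nu_A(z)\bigl(h_N(s,y+z)-h_N(s,y)\bigr)^2\ud s\le CN^{d-2}\int_0^{N^2T}\rho_s\ud s\le CN^{d/2}. \]
Hence $N^{-d/2}\mathcal M_A\to0$ in $L^2$. Since $\nu_A$ is centred, Taylor's formula gives, uniformly in $s$,
\[ N^{-d}\sum_y\bigl|N^2L_Ah_N(s,y)-D_A(\cL h)(s/N^2,y/N)\bigr|\le C\sum_z\nu_A(z)|z|^2\min(1,|z|/N), \]
which tends to $0$. By~\eqref{eq:scaled-density}, the integral in~\eqref{eq:dynkin}, multiplied by $N^{-d/2}$, therefore differs from $\fa_N(\partial_th+D_A\cL h)$ by a term that tends to $0$ in $L^1$.

Subtracting the identities for $A$ and $B$ eliminates $\mathcal K$ and gives~\eqref{eq:linear} in the limit. If $h\ge0$ and $h$ is supported in $\{t>0\}$, then $\mathcal K\ge0$, and~\eqref{eq:dynkin} gives $\fa(\partial_th+D_A\cL h)\ge0$; similarly for $\fb$. By separability, these statements hold for all $h$ simultaneously.
\end{proof}

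\subsection{Growth of the limit}

The proof of Lemma~\ref{lem:unique} needs pointwise control near $t=0$, and for this the variance bound of Lemma~\ref{lem:variance} is not enough. The tracer provides better tails.

\begin{lemma}
\label{lem:growth}
Almost surely, $\fa$ and $\fb$ have densities $a$ and $b$, and both satisfy~\eqref{eq:growth}.
\end{lemma}
\begin{proof}
We treat $\fa$. Define $O(r,y):=\{(t,x):r^2/4<t<5r^2,\ |x-y|<3r\}$.

\emph{Step 1: the range of the tracer.} Let $\tilde Y$ be the sum of those jumps of $Y^0$ that have length at most $N$. The probability that $\tilde Y$ and $Y^0$ differ by time $5N^2$ is at most $5N^2(\nu_A+\nu_B)(\{z:|z|>N\})$, which tends to $0$. For a unit vector $e$, hypothesis \HM\ gives
\[ \sum_{|z|\le N}\nu_\bullet(z)\bigl(\re^{e\cdot z/N}-1\bigr)\le\frac1N\sum_{|z|>N}\nu_\bullet(z)|z|+\frac1{N^2}\sum_z\nu_\bullet(z)|z|^2\le\frac C{N^2}. \]
So $\exp(e\cdot\tilde Y_s/N-Cs/N^2)$ is a supermartingale. Taking for $e$ the coordinate vectors and their negatives, we obtain, for $\ell\ge1$,
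\begin{equation}
\label{eq:tracer-tail}
\limsup_{N\to\infty}\;\sup_{t\le5}\PP\bigl(|Y^0_{N^2t}|\ge\ell N\bigr)\le C\re^{-c\ell}.
\end{equation}

\emph{Step 2: a tail bound.} Let $F:=\fa_N(O(1,y))$, so that $\E F\le C$ by~\eqref{eq:scaled-density}. By Lemma~\ref{lem:tracer}, adding a particle at $x$ changes $F$ by at most
\[ N^{-d/2}\int_{1/4}^5\1{|Y^x_{N^2t}-Ny|<3N}\ud t\le5N^{-d/2}. \]
Let $\cG$ be generated by the particles that start within distance $(\ell+3)N$ of $Ny$, and set $F':=\E[F\mid\cG]$. Wu's inequality applies to $F'$ with $\eta=5N^{-d/2}$ and $v=C\ell^d$. Hence
\[ \limsup_{N\to\infty}\;\sup_y\PP(F'-\E F>\lambda)\le\exp(-c\lambda^2/\ell^d). \]
Apply the Poincar\'e inequality to the remaining particles, conditionally on $\cG$. By the Cauchy--Schwarz inequality and translation invariance,
\[ \E(F-F')^2\le CN^{-d}\sum_{\text{types}}\int_{1/4}^5\sum_{|z-Ny|<3N}\PP\bigl(|Y^0_{N^2t}|\ge\ell N\bigr)\ud t. \]
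Choose $\ell=\lambda^{1/d}$ and use~\eqref{eq:tracer-tail} and Chebyshev's inequality. After adjusting constants, we obtain, for all $\lambda\ge1$,
\[ \limsup_{N\to\infty}\;\sup_y\PP\bigl(\fa_N(O(1,y))>\lambda\bigr)\le C\exp(-c\lambda^{1/d}). \]
Now $\fa_N(O(r,y))=r^{2+d/2}\fa_{rN}(O(1,y/r))$, and the mass of an open set is lower semicontinuous in the vague topology. So the variables $Z(r,y):=r^{-2-d/2}\fa(O(r,y))$ satisfy
\begin{equation}
\label{eq:Z-tail}
\PP(Z(r,y)>\lambda)\le C\exp(-c\lambda^{1/d}),\quad\text{for all }r>0,\ y\in\R^d,\ \lambda>0.
\end{equation}

\emph{Step 3: pointwise bounds.} By Lemma~\ref{lem:limit}, the mollifications of $\fa$ are non-negative subsolutions of a heat equation with constant coefficients. On $[r^2,4r^2]\times\{|x-y|\le r\}$, such a subsolution is bounded by $Cr^{-d-2}$ times its integral over $[r^2/2,4r^2]\times\{|x-y|\le2r\}$~\cite[Chapter~VI]{lieberman}. Hence $\fa$ has a density $a$, and
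\[ a\le Cr^{-d/2}Z(r,y)\quad\text{almost everywhere on }[r^2,4r^2]\times\{|x-y|\le r\}. \]
Given $T$, fix $k_0\in\Z$ with $4^{1-k_0}\ge T$, and consider $r=2^{-k}$ with $k\ge k_0$, and $y\in r\Z^d$. As $d\le3$, the corresponding cylinders cover $(0,T)\times\R^d$. By~\eqref{eq:Z-tail}, the probabilities of the events $\{Z(r,y)>r^{-1/4}(1+|y|)\}$ are summable over these pairs $(r,y)$. By the Borel--Cantelli lemma, $Z(r,y)\le C'r^{-1/4}(1+|y|)$ for all of them, with a random finite $C'$. Since $d/2+1/4\le7/4$, this gives~\eqref{eq:growth}.
\end{proof}

\subsection{Segregation}

Here we use the over-filling lemma in the opposite direction: during most short windows few particles die, so there is little coexistence.

\begin{lemma}
\label{lem:segregation}
Almost surely, $\min(a,b)=0$ almost everywhere.
\end{lemma}
\begin{proof}
Fix $0<t_0<t_1$ and a half-open unit cube $U\subset\R^d$. In this proof constants may depend on $t_0$ and $t_1$. Take $n$ so large that $\kappa:=2(t_1-t_0)/n<t_0$. For $0\le k<n$, set $s_k:=t_0+(k-1)\kappa/2$, so that the intervals $I_k:=[s_k+\kappa/2,s_k+\kappa)$ partition $[t_0,t_1)$. Define
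\[ M_k:=N^{d/2}M(N^2s_k,N^2\kappa),\qquad\Delta_k:=N^{d/2}\bigl(\rho_{N^2s_k}-\rho_{N^2(s_k+\kappa)}\bigr). \]
By Lemma~\ref{lem:walk}(ii), $N^{d/2}g_\tau/\tau\to0$ when $\tau=N^2\kappa$. So Lemma~\ref{lem:overfill} and~\eqref{eq:scaled-density} give $M_k^4\le C\Delta_k$ for all large $N$. No time belongs to more than two of the intervals $[s_k,s_k+\kappa)$, whence $\sum_k\Delta_k\le2N^{d/2}\rho_{N^2s_0}\le C$. By H\"older's inequality,
\begin{equation}
\label{eq:mean-coexistence}
\limsup_{N\to\infty}\sum_k|I_k|M_k\le Cn^{-1/4}.
\end{equation}

Partition each $I_k\times U$ into finitely many boxes $P$ with all sides at most $\delta$. For $P\subseteq I_k\times U$, let $a_u,b_u$ be the fields of \S\ref{sec:prelim} for $s=N^2s_k$. For a function $f_u(y)$, write
\[ S_P(f):=N^{-d/2}\int\sum_y\1{(t,y/N)\in P}\,f_{N^2(t-s_k)}(y)\ud t. \]
Then $\fa_N(P)$ is at most the corresponding quantity for the extended trajectories of the $A$-particles alive at time $s$. Given $\cF_s$, that quantity is a sum of independent terms in $[0,\delta N^{-d/2}]$, with mean $S_P(a_\cdot)$. Its conditional variance is thus at most $\delta N^{-d/2}S_P(a_\cdot)$, which tends to $0$ in mean. The same holds for $B$, so
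\[ \E\min\bigl(\fa_N(P),\fb_N(P)\bigr)\le\E\min\bigl(S_P(a_\cdot),S_P(b_\cdot)\bigr)+o(1). \]
Next we compare $a_\cdot$ and $b_\cdot$ with their averages over $P$. We have
\[ \E|a_u(y)-a_{u'}(y')|\le\rho_s\,\|p^A_u(y-\cdot)-p^A_{u'}(y'-\cdot)\|_1, \]
and similarly for $b_\cdot$. Let $\varpi(\delta)$ be the larger, over the two types, of the limits superior in~\eqref{eq:llt}. By~\eqref{eq:scaled-density},
\[ \E\min\bigl(S_P(a_\cdot),S_P(b_\cdot)\bigr)\le\E S_P\bigl(\min(a_\cdot,b_\cdot)\bigr)+C|P|\varpi(\delta)+o(1). \]
By translation invariance, the first terms on the right, summed over the boxes in $I_k\times U$, equal $(1+o(1))|I_k|M_k$.

Finally, $\int_P\min(a,b)\le\min(\fa(P),\fb(P))$, and $(\fa_N(P),\fb_N(P))$ converges in distribution to $(\fa(P),\fb(P))$ along our sequence. Fatou's lemma and~\eqref{eq:mean-coexistence} give
\[ \E\int_{t_0}^{t_1}\!\!\int_U\min(a,b)\ud x\ud t\le Cn^{-1/4}+C\varpi(\delta). \]
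Let $\delta\to0$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
For a limit point $(\fa,\fb,W)$, set $u:=a-b$. By Lemma~\ref{lem:segregation}, $a=u^+$ and $b=u^-$, so that $D_Aa-D_Bb=\varphi(u)$. By Lemmas~\ref{lem:limit} and~\ref{lem:growth}, $u$ is almost surely a solution of~\eqref{eq:stefan}, and by Lemma~\ref{lem:unique} it is the only one. Given two limit points, couple them so that they have the same $W$ and are conditionally independent given $W$. Lemma~\ref{lem:unique} shows that they then coincide. Hence $u$ is a measurable function of $W$, and all limit points have the same law. This proves the convergence in distribution.

Let $V:=[0,1]\times[0,1)^d$. By Lemma~\ref{lem:variance}(i) and~\eqref{eq:scaled-density}, $\fa_N(V)$ is bounded in $L^2$, so $\E\fa_N(V)\to m:=\E\int_Vu^+<\infty$. Since $\E\fa_N(V)=N^{-2-d/2}\lceil N\rceil^d\int_0^{N^2}\rho_s\ud s$, this says that
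\[ \lim_{t\to\infty}t^{d/4-1}\int_0^t\rho_s\ud s=m. \]
Theorem~\ref{thm:order} shows that $m>0$. As $\rho_t$ is non-increasing, the monotone density theorem~\cite[Theorem~1.7.2]{bgt} gives~\eqref{eq:constant}.
\end{proof}

\appendix

\section{Construction of the process and the tracer}
\label{sec:construction}

\begin{proof}[Proof of Proposition~\ref{prop:exists}]
Fix $\delta>0$ and an interval $I=[n\delta,(n+1)\delta]$. Counting measure is invariant for both walks, so the restrictions to $I$ of the extended trajectories form a Poisson process whose law, after a shift of time, does not depend on $n$. Link two distinct sites if some trajectory visits both of them during $I$. Let $V_\bullet$ be the number of sites visited by $X^\bullet$ up to time $\delta$, and set
\[ m:=\mu\,\E[V_A(V_A-1)]+\mu\,\E[V_B(V_B-1)]. \]
As $V_\bullet-1$ is dominated by a Poisson variable of mean $\delta|\nu_\bullet|$, we may choose $\delta$ so that $m<1$. By the multivariate Mecke formula~\cite[Theorem~4.4]{lp}, the expected number of chains of $k$ links from the origin that use $k$ distinct trajectories is at most $m^k$. A shortest chain between two sites uses distinct trajectories, so all clusters of linked sites are almost surely finite. Each cluster is visited during $I$ by finitely many trajectories, which stay in it throughout $I$ and make finitely many jumps, at distinct times. The annihilation rule therefore determines the evolution on $I$, cluster by cluster. Induction on $n$ defines the process for all time, in a translation-covariant way.

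By mass transport, $\mu-\E A_t(0)$ is the expected number of deaths of $A$-particles at the origin up to time $t$. The same is true for $B$, and deaths occur in pairs. So $\E A_t(0)=\E B_t(0)$, and this quantity is non-increasing. It is positive because, with positive probability, an $A$-particle stays at the origin throughout $[0,t]$ and no $B$-trajectory visits the origin in that time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tracer}]
By symmetry, suppose that the new particle has type $A$. Its trajectory merges only finitely many clusters in each interval $I$, so we may argue by induction over the jumps in each cluster. We claim that at all times the live particles of the old and new systems are the same, apart from one particle, the \emph{carrier}, which is either
\begin{enumerate}[label=(\alph*)]
\item an $A$-particle that is alive only in the new system, or
\item a $B$-particle that is alive only in the old system.
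\end{enumerate}
Before the rule is applied at time $0$, we are in case (a). Jumps preserve the claim, and so does an application of the rule at any site that does not hold the carrier.

Consider an application of the rule at the site of the carrier, in case (a). Suppose that the old system has $m$ live $A$-particles and $n$ live $B$-particles there. If $m\ge n$, the survivors in the old system are the $m-n$ lowest-marked of its $m$ $A$-particles. They are among the $m+1-n$ survivors in the new system, so we remain in case (a). If $m<n$, the survivors are the $n-m$ lowest-marked $B$-particles in the old system, and the $n-m-1$ lowest-marked in the new one, so we pass to case (b). Case (b) is handled by exchanging both the systems and the types. This proves the claim.

Let $Y^x_t$ and $\sigma^x_t$ be the position and the type of the carrier. A change of carrier does not alter $Y^x$, so $Y^x$ jumps exactly when the current carrier does. The identity of the carrier is adapted, and each trajectory has increments independent of the past, so $Y^x$ has the stated jump rates. The last assertion follows from translation invariance.
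\end{proof}

\section{Uniqueness for the Stefan problem}
\label{sec:uniqueness}

We use the classical device of integrating the Stefan problem in time. We also need the following maximum principle; see~\cite{tso} or~\cite[Chapter~VII]{lieberman}. Let $D(t,x)$ be measurable and bounded between positive constants, and let $v$ be continuous on a closed bounded cylinder and belong to $W^{2,1}_{d+1,\mathrm{loc}}$ in its interior. If $\partial_tv-D\cL v\le0$ almost everywhere, and $v\le0$ on the parabolic boundary, then $v\le0$ on the cylinder.

\begin{proof}[Proof of Lemma~\ref{lem:unique}]
Let $u$ and $u'$ be solutions with the same $W$, fix $T$, and set
\[ w(t,x):=\int_0^t\bigl(\varphi(u(s,x))-\varphi(u'(s,x))\bigr)\ud s. \]
By~\eqref{eq:growth}, there is $C'<\infty$ such that
\begin{equation}
\label{eq:w-bound}
|w(t,x)|\le C't^{1/8}(1+|x|)\quad\text{almost everywhere on }(0,2T)\times\R^d.
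\end{equation}
For $h\in C_c^\infty((0,\infty)\times\R^d)$, use the test function $-\int_t^\infty h(s,x)\ud s$ in~\eqref{eq:weak} for both solutions, and subtract. Fubini's theorem gives $\iint(u-u')h=\iint w\,\cL h$, that is, $\cL w=u-u'$. Thus $w$, $\partial_tw$ and $\cL w$ are locally bounded on $\{t>0\}$. By interior $L^p$ estimates for the heat operator, $w$ is continuous there and belongs to $W^{2,1}_{p,\mathrm{loc}}$ for every $p<\infty$. The difference quotients of $\varphi$ lie between $D_A$ and $D_B$, so
\[ \partial_tw=\varphi(u)-\varphi(u')=D(t,x)\,\cL w\quad\text{almost everywhere}, \]
for a measurable function $D$ with values between $D_A$ and $D_B$.

Let $K:=\max(D_A,D_B)\operatorname{tr}Q$ and $\eps>0$, and set $v:=w-\eps\re^{Kt}(1+|x|^2)$. Then $\partial_tv-D\cL v\le0$ almost everywhere. By~\eqref{eq:w-bound}, $v\le0$ on the parabolic boundary of $[s,T]\times\{|x|\le\ell\}$ for all small $s>0$ and all large $\ell$. The maximum principle gives $v\le0$ on $(0,T]\times\R^d$, and letting $\eps\to0$ gives $w\le0$. By symmetry, $w=0$. Since $T$ was arbitrary, $u-u'=\cL w=0$ almost everywhere.
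\end{proof}

\end{document}
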